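\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{float}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Planted Clique Conjecture}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\floatstyle{ruled}
\newfloat{algorithm}{htbp}{loa}
\floatname{algorithm}{Algorithm}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator*{\avg}{avg}
\def\eps{\epsilon}

\begin{document}

\title{Spiked Tensors and Planted Cliques}
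\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle
\begin{abstract}
Tensor PCA is the problem of detecting a rank-one spike
$\lambda v^{\otimes r}$ added to an $n\times\cdots\times n$ tensor of
Gaussian noise. Exhaustive search succeeds once $\lambda$ is a large
multiple of $\sqrt n$, while the known polynomial-time algorithms need
$\lambda$ to be about $n^{r/4}$. We show that this gap follows from the
planted clique conjecture for ordinary graphs. If cliques of size
$o(\sqrt N)$ planted in $G_{N,1/2}$ cannot be detected in polynomial time,
then, for every $r\ge3$ and $\delta>0$, neither can a spike of strength
$n^{r/4-\delta}$. Earlier reductions started from assumptions about
hypergraphs or random XOR systems. As a consequence, the known bounds for
certifying the $2$-norm of a Gaussian tensor have the best possible
exponent. The proof uses the parity tensor of a graph as a pseudorandom
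generator, and turns any algorithm that breaks this generator into a faster
algorithm for planted clique.
\end{abstract}

\section{Introduction}

The largest clique of the random graph $G_{N,1/2}$ has about $2\log_2N$
vertices, so a planted clique that is much larger can be detected by
exhaustive search. Jerrum \cite{Jer92} and Ku\v{c}era \cite{Kuc95} asked
when this can be done efficiently. Alon, Krivelevich and Sudakov
\cite{AKS98} found cliques of size $\kappa\sqrt N$ in polynomial time for
every constant $\kappa>0$. The exponent of the running time grows as
$\kappa$ shrinks, and the best known bound on it is
$\log_2(1/\kappa)+O(1)$ \cite{KM26}. The belief that $\sqrt N$ is a true
barrier is supported by lower bounds in restricted models \cite{BHK19}, and
it underlies many hardness results in statistics \cite{BR13,BBH18,BB20}.

The \emph{advantage} of an algorithm is its acceptance probability on
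planted instances minus its acceptance probability on pure noise. We say
that an algorithm \emph{detects} cliques of size $k$ if, given $k$, it has
advantage at least $3/4$ in telling $G_{N,1/2}$ with a randomly placed
$k$-clique from $G_{N,1/2}$. We use the conjecture at its usual threshold
(see \cite{BB20}).

\begin{conjecture}
If $k(N)=o(\sqrt N)$, then no randomized polynomial-time algorithm detects
cliques of size $k(N)$ for infinitely many $N$.
\end{conjecture}

Frieze and Kannan \cite{FK08} connected this problem to the $2$-norm of a
tensor,
\[
\|Y\|_2=\max_{\|x\|=1}|Y(x,\ldots,x)|.
\]
The entries of the $r$-parity tensor of a graph are the products of the
$\pm1$ edge variables among $r$ vertices. Frieze and Kannan for $r=3$, and
Brubaker and Vempala \cite{BV09} for all $r$, showed that maximizing this
tensor would reveal cliques of size about $N^{1/r}$. Brubaker and Vempala
suggested reading this as evidence that tensor maximization is hard even on
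natural random inputs.

The random input that has since become standard is \emph{tensor PCA},
introduced by Montanari and Richard \cite{MR14}. One must distinguish
\[
W \qquad\text{from}\qquad Y=\lambda v^{\otimes r}+W,
\]
where $W\in(\R^n)^{\otimes r}$ has independent $N(0,1)$ entries and $v$ is
a uniformly random unit vector. Since $\|W\|_2=O(\sqrt n)$ with high
probability, the norm reveals the spike when $\lambda\gg\sqrt n$. Efficient
algorithms are known for $\lambda\ge n^{r/4}\log^{O(1)}n$
\cite{MR14,HSS15,WEM19}, and low-degree polynomials fail at polynomially
smaller $\lambda$ \cite{KWB19}.

The known reductions to this problem begin with an assumption that is
itself about tensors. Zhang and Xia \cite{ZX18} and Brennan and Bresler
\cite{BB20} assume that variants of planted clique in \emph{hypergraphs} are
hard. Bresler and Harbuzova \cite{BH26} start from noisy XOR systems near
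their conjectured threshold. Luo and Zhang \cite{LZ20} raised the problem of
basing such tensor problems on planted clique in graphs. Our main theorem
does so for tensor PCA, at every order and with the conjectured exponent.

\begin{theorem}\label{thm:main}
Assume the Planted Clique Conjecture. Fix $r\ge3$ and $\delta>0$, and let
$0\le\lambda(n)\le n^{r/4-\delta}$ be computable in time polynomial in $n$.
Then every randomized polynomial-time algorithm has advantage $o(1)$ in
tensor PCA of order $r$.
\end{theorem}

The same holds when the noise is symmetric, because the input can be
symmetrized.

The obstacle to such a reduction is a shortage of randomness. A graph on $n$
vertices has fewer than $n^2$ random bits, and the tensor has $n^r$ entries.
Constructions like the parity tensor have the right spike, but their noise
is far from independent, and an algorithm for Gaussian noise need not work
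on them. We do not try to make the noise independent. We show instead that
an algorithm which notices the dependence can be used to speed up the
computation of subgraph counts, by enough to refute the conjecture.

The argument applies to a discrete problem, to which tensor PCA algorithms
are easily adapted. Let $\cE$ be the family of nonempty subsets of $[n]$
with at most $r$ elements.

\begin{definition}
A \emph{dense-set test} with slack $\eta>0$ is a randomized polynomial-time
algorithm that reads independent signs $(B_e)_{e\in\cE}$ and behaves as
follows for $n$ in some infinite set $\cN$. It accepts with probability
$o(1)$ if the signs are unbiased. It accepts with probability $1-o(1)$
whenever $\E B_e=\nu\,\one[e\subseteq S]$ for all $e$, for some
$|S|\ge n^{1/2-\eta}$ and some $\nu\ge n^{-\eta}$.
\end{definition}

For example, an algorithm that detects all such dense subhypergraphs of a
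random $r$-uniform hypergraph is a dense-set test.

\begin{theorem}\label{thm:speedup}
If a dense-set test exists for some $r\ge3$ and $\eta>0$, then one of the
following holds.
\begin{enumerate}
\item[(a)] For some $\eps>0$, cliques of size $\lceil N^{1/2-\eps}\rceil$
can be detected in polynomial time for infinitely many $N$.
\item[(b)] There is a constant $C$ such that, for every $\kappa>0$, cliques
of size $\lceil\kappa\sqrt N\rceil$ can be detected in time
$O_\kappa(N^C)$ for infinitely many $N$.
\end{enumerate}
\end{theorem}

In (b) the exponent does not depend on $\kappa$. This is why we need no
assumption on how fast the complexity of planted clique grows. Theorem
\ref{thm:main} also gives the kind of hardness suggested in \cite{BV09}, now
for Gaussian tensors.

\begin{corollary}\label{cor:norm}
Assume the Planted Clique Conjecture. Fix $r\ge3$ and a rational
$0<\delta<1/8$, and let $\lambda=n^{r/4-\delta}$. No polynomial-time
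algorithm does any of the following with probability bounded away from zero.
\begin{enumerate}
\item Given $Y$, find a unit vector $x$ with $|\langle x,v\rangle|=\Omega(1)$.
\item Given $Y$, find a unit vector $x$ with
$|Y(x,\ldots,x)|\ge n^{1/2-r/4+2\delta}\|Y\|_2$.
\item Given $W$, certify that $\|W\|_2\le\lambda/2$, using an upper bound on
the norm that is valid for every input.
\end{enumerate}
\end{corollary}

Two questions remain open. We use the conjecture for all $k=o(\sqrt N)$, and
we do not know whether its weaker form for $k\le N^{1/2-\eps}$ suffices.
Also, a dense-set test must tolerate a polynomially small bias, so we do not
settle the question in \cite{LZ20} about true cliques in hypergraphs.

\subsection{Overview of analysis}

We study a multilinear form $F_A$, which is a normalized signed count of the
copies of a fixed graph on $t$ vertices. Brute force evaluates it in time
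$n^t$. Most of the work goes into evaluating it in time $n^{O(1)}$, with an
exponent independent of $t$ (Theorem \ref{thm:eval}).

In Section \ref{sec:predict} we round the values of $F_A$ to signs and give
them to the dense-set test. A clique in the graph produces a dense set, as
shown in Section \ref{sec:clique}. So either the test detects the clique, or
it notices that the signs are dependent. In the second case it weakly
predicts $F_A(x_1\cdots x_r)$ from values in which at least one factor $x_i$
is missing. This step follows Nisan and Wigderson \cite{NW94}, with a design
like that of Babai, Nisan and Szegedy \cite{BNS92}. Section \ref{sec:masks}
turns the weak prediction into an accurate one. We alternate this prediction
with the removal of one vertex from the fixed graph, in the spirit of
Impagliazzo and Wigderson \cite{IW01}.

Used directly, each prediction would multiply the error by a power of $n$,
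and the exponent would again depend on $t$. Section \ref{sec:merge} prevents
this by linearizing the predictor and refitting it by least squares. The fit
is justified by the sampling bound of Section \ref{sec:sampling}.

Finally, Section \ref{sec:finding} adds up many signed counts to detect
small cliques. Signed counts are a standard tool for this, see \cite{KM26}.
Our use of vertex resampling, there and in Section \ref{sec:masks}, draws on
Hirahara and Shimizu \cite{HS24} and Nagda and Raghavendra \cite{NR25}.

\section{Preliminaries}

\subsection{Conventions}\label{sec:conv}

We fix $r$, take $\eta<1/2$ to be rational, and put
\[
K=4r+8,\qquad a=r+K,\qquad p=3a+1.
\]
The parameter $t$ is constant as $n\to\infty$, and constants hidden in
asymptotic notation may depend on it. An exponent of $n$ is called
\emph{fixed} if it does not depend on $t$. Real numbers are kept to
polynomially many bits, and we ignore the exponentially small errors that
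result. The function $\clip$ rounds a number to the nearest point of
$[-1,1]$. For a random variable, $\|\cdot\|_q$ is the $L^q$ norm.

Graphs are arrays of signs. Let $\cP(N,\rho)$ be $G_{N,1/2}$ with a clique
planted on a set that contains each vertex independently with probability
$\rho$. To \emph{thin} a graph at rate $\theta$, keep each vertex with
probability $\theta$ and redraw every pair that has an endpoint not kept.
This maps $\cP(N,\rho)$ to $\cP(N,\theta\rho)$.

It suffices to work with this model. If a graph on $100N$ vertices has a
randomly placed $k$-clique, its first $N$ vertices induce a graph within
total variation distance $1/50$ of $\cP(N,k/100N)$ \cite{DF80}. Hence an
algorithm with advantage $4/5$ for $\cP(N,\rho)$ detects, after thinning,
cliques of any size $k\ge100N\rho$ in graphs on $100N$ vertices. In
particular, if Theorem \ref{thm:speedup}(a) is false, then the following
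holds.
\begin{quote}
\textbf{(H)} For every $t$ and rational $\eps>0$, every polynomial-time
algorithm has advantage less than $4/5$ for $\cP(tn,n^{-1/2-\eps})$, for all
large $n$.
\end{quote}

Let $T_\theta$ be the noise operator on the uniform cube that redraws each
coordinate with probability $1-\theta$. We use the hypercontractive and
reverse hypercontractive inequalities \cite{OD14,MORSS06} in the forms
\begin{equation}\label{eq:hyper}
\|T_{1/3}f\|_{4}\le\|f\|_2,
\qquad
\|T_{1/2}f\|_{-1}\ge\|f\|_{1/2}\quad(f\ge0).
\end{equation}
We also use that a polynomial of degree $d$ on the cube satisfies
$\|f\|_q\le(q-1)^{d/2}\|f\|_2$ for $q\ge2$ \cite{OD14}.

\subsection{Parity forms}

\begin{definition}
A \emph{shape} is a graph $H$ on $[t]$, with $t\ge K$, in which each of the
\emph{hubs} $1,\ldots,K$ is adjacent to all other vertices. A \emph{core} is
a family $A$ of $n\times n$ sign matrices $A^{ij}$, one for each edge
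$ij\in H$. Let $\X=\{\pm1\}^{[t]\times[n]}$, a group under the entrywise
product. For $x\in\X$, define
\[
F_A(x)=n^{-t/2}\sum_{h\in[n]^t}\ \prod_{ij\in H}A^{ij}_{h_ih_j}\prod_{i=1}^t x_{i,h_i}.
\]
\end{definition}

We think of $A$ as a graph with $t$ parts of size $n$. When $H$ is complete,
$F_A$ is an off-diagonal block of the parity tensor evaluated at unit
vectors. For uniform $A$ and any $x$, the terms are orthogonal, so
$\|F_A(x)\|_2=1$.

Two identities will be useful. First, let $Q=Q_1\times\cdots\times Q_t$ be a
box. The indicator of $Q_i$ is the average of two sign vectors. By
multilinearity,
\begin{equation}\label{eq:box}
\text{the sum of the terms of $F_A(x)$ with $h\in Q$ equals }
2^{-t}\sum_\sigma F_A(x\sigma),
\end{equation}
where $\sigma$ runs over a list of $2^t$ elements of $\X$ determined by $Q$.
Second, let $m\in\X$. For each $i$, choose one edge $ij\in H$ and multiply
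$A^{ij}_{hh'}$ by $m_{i,h}$. The resulting core $A^m$ satisfies
\begin{equation}\label{eq:gauge}
F_{A^m}(xm)=F_A(x).
\end{equation}

\subsection{The effect of a clique}\label{sec:clique}

Add a part $0$ of $n$ vertices, called \emph{roots}. Root $\alpha$ has a row
$y_\alpha\in\X$ of edges to the other parts. For a set $e$ of roots, possibly
empty, write $y_e=\prod_{\alpha\in e}y_\alpha$. Let $A$ and the rows be
uniform, and fix a vertex set $S$ with parts $S_0,\ldots,S_t$. Let $F^S_e$ be
the value of $F_A(y_e)$ after all variables with both ends in $S$ are
overwritten with $1$. Write
\[
F^S_e=\sum_{J\subseteq[t]}\Phi_J,
\]
where $\Phi_J$ collects the tuples $h$ with $\{i:h_i\in S_i\}=J$. Define
\[
\mu=n^{-t/2}\prod_{i=1}^t|S_i|,
\qquad
\tilde F_e=\mu\,\one[e\subseteq S_0]+\sum_{|J|<K}\Phi_J .
\]

\begin{lemma}\label{lem:clique}
Suppose that $|S_i|\le\sqrt n$ for all $i\in[t]$ and that $n$ is large.
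\begin{enumerate}
\item Every $\Phi_J$ has $\|\Phi_J\|_2\le1$. If $J\ne\emptyset,[t]$, then
$\|\Phi_J\|_2\le n^{-1/4}$. If $e\subseteq S_0$, then $\Phi_{[t]}=\mu$.
\item $\|F^S_e-\tilde F_e\|_2\le2^tn^{-K/4}$.
\item There are at most $n^K$ vectors $\sigma_\tau\in\X$, $\tau\in\cT$,
depending only on $S$, such that
\[
\tilde F_e=\mu\,\one[e\subseteq S_0]+2^{-t}\sum_{\tau\in\cT}c_{\tau,e}F_A(y_e\sigma_\tau).
\]
Here $A$ and $y_e$ are the variables before overwriting. Each $c_{\tau,e}$
is a product of $O(1)$ entries of $A$ and of the rows $y_\alpha$ with
$\alpha\in e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $J\ne[t]$, and let $\partial J$ be the set of $i\in J$ that have a
neighbor outside $J$. If $ij\in H$ and $i\notin J$, the variable
$A^{ij}_{h_ih_j}$ in the term of $h$ has not been overwritten. So two terms
of $\Phi_J$ are orthogonal unless their tuples agree outside
$J\setminus\partial J$. Counting the remaining pairs gives
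\[
\|\Phi_J\|_2^2\le n^{-t}\cdot n^{t-|J|}\cdot n^{|\partial J|/2}\cdot n^{|J\setminus\partial J|}
=n^{-|\partial J|/2}.
\]
If $J\neq\emptyset$, then $\partial J\ne\emptyset$. If $|J|\ge K$, then
$|\partial J|\ge K$: either some hub lies outside $J$ and $\partial J=J$, or
all hubs lie in $\partial J$.

Now let $J=[t]$. If $e\subseteq S_0$, every term equals $n^{-t/2}$, so
$\Phi_J=\mu\le1$. Otherwise the row of a root outside $S_0$ makes the terms
orthogonal, and $\|\Phi_J\|_2^2\le n^{-t/2}\le n^{-K/2}$. This proves the
first two statements.

For the third, fix $J$ with $|J|<K$ and a tuple $w\in\prod_{i\in J}S_i$. The
tuples of $\Phi_J$ that extend $w$ form a box. On this box, overwriting
multiplies every term by the same sign,
\[
\prod_{ij\in H,\ i,j\in J}A^{ij}_{w_iw_j}\ \prod_{\alpha\in e\cap S_0}\ \prod_{i\in J}(y_\alpha)_{i,w_i}.
\]
Apply (\ref{eq:box}) to each box. This gives at most $4^tn^{K/2}\le n^K$
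vectors.
\end{proof}

\subsection{A sampling bound}\label{sec:sampling}

The next lemma says that certain tables are controlled by their values on a
few random slices. For $q=1$ it is the familiar matrix-concentration
analysis of least squares \cite{CDL13}.

Fix \emph{features} $\phi_1,\ldots,\phi_q:[M]^q\to\R^D$ of Euclidean norm at
most $1$. A \emph{coefficient family} $\psi$ consists of functions
$\psi_1,\ldots,\psi_q:[M]^q\to\R^D$ such that $\psi_i(b)$ does not depend on
$b_i$. It defines the table
\[
(L\psi)(b)=\sum_{i=1}^q\langle\phi_i(b),\psi_i(b)\rangle .
\]
Let $P_1,\ldots,P_q$ be independent multisets, each consisting of $m$
independent uniform samples from $[M]$. For $E\subseteq[q]$, let
$\|\cdot\|_E$ be the root-mean-square norm over the \emph{face} on which
$b_i\in P_i$ for $i\in E$ and $b_i\in[M]$ for $i\notin E$. For $\zeta>0$, put
\[
\|\psi\|^2=\sum_{E\subseteq[q]}\sum_{i=1}^q\|\psi_i\|_E^2,
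\qquad
\cQ(\psi)=\sum_{E\ne\emptyset}\|L\psi\|_E^2+\zeta\|\psi\|^2 .
\]

\begin{lemma}\label{lem:sampling}
With probability at least $1-qDM^{2q}e^{-m\zeta^2/8}$, every coefficient
family satisfies
\[
\|L\psi\|_\emptyset^2\le10^q\,\cQ(\psi).
\]
\end{lemma}
\begin{proof}
We use induction on $q$, the case $q=0$ being trivial. For $c\in[M]$, let
$L^c$ and $\cQ^c$ be the objects in $q-1$ coordinates defined by the features
$\phi_i(\cdot,c)$, $i<q$. We may assume that the bound holds for each $c$.
For functions of the first $q-1$ coordinates, let
$\|\cdot\|_*^2=\sum_{E\subseteq[q-1]}\|\cdot\|_E^2$. Define
\[
Q_c(\psi_q)=\min_{\psi'}\ \big\|\langle\phi_q(\cdot,c),\psi_q\rangle+L^c\psi'\big\|_*^2+\zeta\|\psi'\|^2,
\]
where $\psi'$ ranges over coefficient families in $q-1$ coordinates. This is
a quadratic form in $\psi_q$, it does not depend on $P_q$, and
$0\le Q_c(\psi_q)\le\|\psi_q\|_*^2$. By the matrix Hoeffding inequality
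\cite[Theorem 1.3]{Tro12}, except with probability
$DM^{q}e^{-m\zeta^2/8}$ we have, for all $\psi_q$,
\[
\avg_{c\in[M]}Q_c(\psi_q)\le\avg_{c\in P_q}Q_c(\psi_q)+\zeta\|\psi_q\|_*^2 .
\]
Write $\psi^c=(\psi_i(\cdot,c))_{i<q}$. Taking $\psi'=\psi^c$ on the right
gives
\begin{equation}\label{eq:avgQ}
\avg_{c\in[M]}Q_c(\psi_q)\le\cQ(\psi).
\end{equation}

For each $c\in[M]$, let $\psi'_c$ attain the minimum, and let
$u_c=\langle\phi_q(\cdot,c),\psi_q\rangle+L^c\psi'_c$. Then
\[
(L\psi)(\cdot,c)=u_c+L^c(\psi^c-\psi'_c).
\]
Therefore
\[
\cQ^c(\psi^c-\psi'_c)\le
2\sum_{\emptyset\ne E\subseteq[q-1]}\|(L\psi)(\cdot,c)\|_E^2+2\zeta\|\psi^c\|^2+2Q_c(\psi_q).
\]
By (\ref{eq:avgQ}), the average of the right side over $c\in[M]$ is at most
$4\cQ(\psi)$. Since $\|u_c\|_\emptyset^2\le Q_c(\psi_q)$, the induction
hypothesis gives
\[
\|L\psi\|_\emptyset^2\le2\cQ(\psi)+2\cdot10^{q-1}\cdot4\cQ(\psi)\le10^q\cQ(\psi).
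\]
The induction applies the matrix inequality at most $qM^q$ times, and a
union bound finishes the proof.
\end{proof}

\section{Evaluating parity forms in fixed polynomial time}\label{sec:eval}

In this section we assume that (H) holds and that $\cD$ is a dense-set test
with slack $\eta$. All statements are for large $n\in\cN$.

\begin{definition}
An \emph{$\ell$-slot estimator} for a shape $H$ is a randomized algorithm
that receives a core $A$ and vectors $s_1,\ldots,s_\ell\in\X$ and returns a
number. It is \emph{accurate} if, for every choice of the slots,
\[
\big\|\text{output}-F_A(s_1\cdots s_\ell)\big\|_2=O(n^{-p}),
\]
where $A$ is uniform and the norm is over $A$ and the coins. It is
\emph{fast} if, given $\ell$ lists of $O(n^{C_0})$ vectors each, the table of
its outputs on all tuples from the lists, with the same $A$ and the same
coins, can be computed in time $O(n^{C_1})$.
\end{definition}

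The exponents $C_0$ and $C_1$ are fixed and will be chosen below. Slots that
are not needed are filled with the all-ones vector $\one$.

\begin{theorem}\label{thm:eval}
Every shape has a fast and accurate $2r$-slot estimator.
\end{theorem}

We first explain the recursion and then supply its main step.

\subsection{Warm-up: peeling and merging}

Suppose for a moment that $F_A(x_1\cdots x_r)$ were given by an exact formula
in the values $F_A(z\prod_{i\in E}x_i)$, where $E$ is a proper subset of
$[r]$ and $z$ comes from a short list. Group $2r$ slots into $r$ pairs, and
let $x_i$ be the product of the $i$th pair. Every value in the formula would
then need at most $2r-1$ slots, counting one for $z$. On the other hand,
summing explicitly over the last part removes a vertex from $H$ at the price
of one more slot. By alternating these two moves we would remove all but $K$
vertices, using only tables with at most $2r$ indices. The next two lemmas
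carry this out for approximate values.

\begin{lemma}[Peeling]\label{lem:peel}
Let $H$ have $t>K$ vertices. If $H-t$ has a fast and accurate $2r$-slot
estimator, then $H$ has a fast and accurate $(2r-1)$-slot estimator.
\end{lemma}
\begin{proof}
Let $A'$ and $x'$ be the restrictions of $A$ and $x=s_1\cdots s_{2r-1}$ to
the first $t-1$ parts. For $c\in[n]$, let $z_c$ have entries $A^{it}_{hc}$ in
the parts $i$ adjacent to $t$, and entries $1$ in the others. Draw independent
signs $\varsigma_c$, and obtain $z'_c$ by multiplying the first part of $z_c$
by $\varsigma_c$. Then
\[
F_A(x)=n^{-1/2}\sum_{c=1}^n x_{t,c}\,\varsigma_c\,F_{A'}(x'z'_c).
\]
Estimate each $F_{A'}(x'z'_c)$ with $z'_c$ in the extra slot. Vertex $1$ is
adjacent to $t$ and $A$ is uniform, so $A'$, $(z'_c)_c$ and
$(\varsigma_c)_c$ are independent. The errors in the sum are therefore
orthogonal, and the total error is $O(n^{-p})$. A table of the new estimator
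needs one table of the old one, with an extra list of length $n$.
\end{proof}

\begin{lemma}[Merging]\label{lem:merge}
If $H$ has a fast and accurate $(2r-1)$-slot estimator, then it has a fast
and accurate $2r$-slot estimator.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:eval}]
For $t=K$ use brute force. For $t>K$, apply Lemma \ref{lem:peel} to the
estimator for $H-t$, and then apply Lemma \ref{lem:merge}.

It remains to choose the exponents. Each construction, including the one for
Lemma \ref{lem:merge} below, computes $O(1)$ tables of an earlier estimator.
It lengthens or creates lists using at most $n^{C_0}$ new vectors each, and it
spends time $O(n^{C_2})$ per tuple on other work. Here $C_0$ and $C_2$ are
fixed exponents. So we may take $C_1=2rC_0+C_2$.
\end{proof}

\subsection{A weak predictor}\label{sec:predict}

Fix a shape $H$. Put $\eps=\eta/(3t)$ and $\Lambda=n^{\eta/3}$. Call $S$
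\emph{typical} if
\[
\tfrac12n^{1/2-\eps}\le|S_i|\le2n^{1/2-\eps}\qquad(0\le i\le t).
\]
For $S$ empty or typical, and $e\in\cE$, define
\[
\nu_e=\clip(\tilde F_e/\Lambda),
\qquad
\bar\nu_e=(\mu/\Lambda)\,\one[e\subseteq S_0].
\]
If $S$ is typical, then $|S_0|\ge n^{1/2-\eta}$ and
$n^{-\eta}\le\mu/\Lambda\le1$.

Order $\cE$ by nondecreasing size. The point of this order is that
\begin{equation}\label{eq:order}
e<e^*\quad\text{implies}\quad e^*\not\subseteq e .
\end{equation}
For $e^*\in\cE$ and numbers $u=(u_e)_{e<e^*}$ in $[-1,1]$, draw independent
signs $B_e$ with mean $u_e$ for $e<e^*$ and mean $\bar\nu_e$ for $e>e^*$. Let
\[
f_{S,e^*}(u)=\tfrac12\big(\Pr[\cD\text{ accepts with }B_{e^*}=1]-\Pr[\cD\text{ accepts with }B_{e^*}=-1]\big).
\]
This function is multilinear and bounded by $1$, so its first and second
partial derivatives are bounded by $1$. Its value and its gradient can be
estimated by running $\cD$ on samples.

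On input $(A,x)$, the \emph{predictor} does the following.
\begin{enumerate}
\item With probability $1/2$, set $S=\emptyset$ and $\varsigma=1$. Otherwise
set $\varsigma=-1$, put each vertex of the $t+1$ parts into $S$ with
probability $n^{-1/2-\eps}$, and output $0$ if $S$ is not typical.
\item Choose $e^*\in\cE$ uniformly. Choose each $\tau^*\in\cT$ with
probability $n^{-K}$, and output $0$ with the remaining probability.
\item Draw the rows $y_\alpha$ uniformly, subject to
$y_{e^*}\sigma_{\tau^*}=x$. Output
$\varsigma\,c_{\tau^*,e^*}\,f_{S,e^*}\big((\nu_e)_{e<e^*}\big)$.
\end{enumerate}
Let $g(A,x)$ be the expected output. It is bounded by $1$, and it is
invariant under permutations of the vertices within each part.

\begin{lemma}\label{lem:predict}
For uniform $A$ and $x$, the correlation $\gamma=\E[g(A,x)F_A(x)]$ is at
least $n^{-a}$.
\end{lemma}
\begin{proof}
Consider the following algorithm for graphs on $(t+1)n$ vertices. Read off
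the core and the rows, compute every $F_A(y_e)$ by brute force, and run $\cD$
on independent signs with means $\clip(F_A(y_e)/\Lambda)$. This takes
polynomial time. Let $\pi_0$ and $\pi_1$ be its acceptance probabilities at
clique rates $0$ and $n^{-1/2-\eps}$. By (H), $\pi_1-\pi_0<4/5$.

For fixed $S$, let $\Delta(S)$ be the acceptance probability of $\cD$ on
signs with means $\nu_e$, averaged over $A$ and the rows, minus its
acceptance probability on signs with means $\bar\nu_e$. By Lemma
\ref{lem:clique}(2), replacing $F_e^S$ with $\tilde F_e$ changes some sign
with probability at most $n^r2^tn^{-K/4}=o(1)$. A random $S$ is typical with
probability $1-o(1)$. The guarantees of $\cD$ now give
\begin{equation}\label{eq:gap}
\Delta(\emptyset)-\E\big[\Delta(S)\,\one[S\text{ typical}]\big]
=\pi_0+(1-\pi_1)-o(1)\ge\tfrac15-o(1).
\end{equation}

Changing the means one at a time, in order, yields
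\[
\Delta(S)=\sum_{e^*}\E\big[(\nu_{e^*}-\bar\nu_{e^*})\,f_{S,e^*}((\nu_e)_{e<e^*})\big].
\]
The polynomial $\tilde F_{e^*}$ has degree $O(1)$ and $L^2$ norm $O(1)$, so
all of its moments are $O(1)$. Removing the clipping from $\nu_{e^*}$
therefore costs $n^{-\omega(1)}$. By Lemma \ref{lem:clique}(3),
\[
\Delta(S)=\frac{1}{2^t\Lambda}\sum_{e^*,\tau^*}
\E\big[F_A(y_{e^*}\sigma_{\tau^*})\,c_{\tau^*,e^*}\,f_{S,e^*}((\nu_e)_{e<e^*})\big]+o(1).
\]
When $x$ is uniform, the rows drawn by the predictor are uniform. Comparing
with (\ref{eq:gap}), and using $|\cE|\le n^r$, we get
\[
\gamma\ge\frac{2^t\Lambda}{2|\cE|\,n^K}\Big(\frac15-o(1)\Big)\ge n^{-a}.\qedhere
\]
\end{proof}

\subsection{From correlation to approximation}\label{sec:masks}

Next we extract $F_A$ from $g$ by averaging over perturbations of the input.
The perturbations must be simple enough that all values on a perturbed core
can be computed from values on the original core. Products of cores are
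taken entrywise.

\begin{lemma}\label{lem:masks}
One can efficiently sample a number $w$, a core $A^\circ$ and a vector
$x^\circ\in\X$, independently of $(A,x)$, such that $|w|\le n^{o(1)}$ and the
following hold.
\begin{enumerate}
\item For uniform $(A,x)$,
\[
\big\|\,\E[w\,g(AA^\circ,xx^\circ)\mid A,x]-\gamma F_A(x)\big\|_2=n^{-\omega(1)}.
\]
\item $F_{AA^\circ}(y)$ is a linear combination of $n^{o(1)}$ values
$F_A(y\sigma)$, with coefficients in $[-1,1]$. The coefficients and the
vectors $\sigma\in\X$ do not depend on $A$ or $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $d=\lceil\log^{2/3}n\rceil$ and
\[
Q(z)=\prod_{i=1}^d\frac{z-2^{-i}}{1-2^{-i}}=\sum_{k=0}^d q_kz^k .
\]
Then $Q(1)=1$ and $\sum_k|q_k|<9$. For every integer $i\ge1$ we have
$|Q(2^{-i})|\le4\cdot2^{-d^2/2}=n^{-\omega(1)}$.

Choose $k$ and $\ell$ uniformly from $\{0,\ldots,d\}$. Keep each vertex
$v\in[t]\times[n]$ with probability $2^{-k}$. Give each vertex two uniform
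vectors $u_v,u'_v\in\mathbb F_2^\ell$, except that $u_v=0$ if $v$ is kept.
Let the entry of $A^\circ$ at the pair $vv'$ be
\[
(-1)^{\langle u_v,u'_{v'}\rangle+\langle u'_v,u_{v'}\rangle}.
\]
Let $x^\circ$ be $1$ at the kept vertices and uniform elsewhere. Finally,
call each matrix of a core, and each of the $t$ parts of a vector, a
\emph{block}. Multiply each block of $(A^\circ,x^\circ)$ by an independent
uniform sign, and let $w$ be the product of these signs times
$(d+1)^2q_kq_\ell2^{kt}$.

The product $\prod_{ij\in H}(A^\circ)^{ij}_{h_ih_j}$ depends only on the
labels $(u_v,u'_v)$ of the vertices of $h$. It is therefore constant on each
of at most $4^{dt}=n^{o(1)}$ boxes. The second statement follows from
(\ref{eq:box}).

For the first, note that the averaging multiplies each monomial in $(A,x)$
by a scalar. Because of the block signs, this scalar is zero unless the
monomial has an odd number of variables in every block. Such a monomial
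touches some number $t'\ge t$ of vertices. If $t'=t$, it is one of the
monomials of $F_A(x)$.

Fix such a monomial, and condition on the kept set. Let $Z$ be the adjacency
matrix over $\mathbb F_2$ of its edge variables, restricted to the columns of
the vertices that are not kept. Averaging over $u$ and $u'$ contributes the
factor $2^{-\ell\operatorname{rank}Z}$, and the sum over $\ell$ turns this
into $Q(2^{-\operatorname{rank}Z})$. Averaging over $x^\circ$ contributes $1$
if all of its $x$-variables are at kept vertices, and $0$ otherwise. Up to
$n^{-\omega(1)}$, the product of these factors is the indicator that all
$t'$ vertices are kept. Hence the scalar is
\[
\sum_k q_k2^{kt}\big(2^{-kt'}\pm n^{-\omega(1)}\big)
=Q(2^{t-t'})\pm n^{-\omega(1)}=\one[t'=t]\pm n^{-\omega(1)}.
\]
By permutation invariance, every monomial of $F_A(x)$ has coefficient
$\gamma n^{-t/2}$ in $g$. Parseval's identity and $\|g\|_2\le1$ complete the
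proof.
\end{proof}

We will also need to control the fourth moment of the error. The following
is a variant of the random self-reduction for polynomials \cite{Lip91}.

\begin{lemma}\label{lem:fourth}
A fast and accurate estimator can be converted into a fast estimator with
the same number of slots whose error is $O(n^{-p})$ in $L^4$.
\end{lemma}
\begin{proof}
Make three copies of each matrix $A^{ij}$, and negate each entry in one copy,
chosen uniformly and independently. The copies sum to $A^{ij}$. So $F_A(x)$
is the sum of $O(1)$ values $F_{A'}(x)$, where each $A'$ is distributed as
$A$ with every entry flipped independently with probability $1/3$. A
\emph{trial} sums the estimates of these values. We output the median of
nine independent trials.

Fix the slots, and let $f(A)$ be the expected absolute error of the original
estimator on $A$. Given $A$, a trial has expected absolute error at most
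$\beta(A)=O(T_{1/3}f(A))$. By Markov's inequality, the median errs by more
than $z$ with conditional probability at most $\binom95(\beta(A)/z)^5$. The
conditional fourth moment of its error is thus $O(\beta(A)^4)$. By
(\ref{eq:hyper}), $\|\beta\|_4=O(\|f\|_2)=O(n^{-p})$.
\end{proof}

\subsection{Merging slots}\label{sec:merge}

\begin{proof}[Proof of Lemma \ref{lem:merge}]
Let $\hat F$ be the given estimator, improved by Lemma \ref{lem:fourth}. Its
coins are drawn once, independently of everything else. It suffices to bound
the error of the new estimator when the slots are uniformly random. Indeed,
we may multiply the slots by independent uniform vectors
$m_1,\ldots,m_{2r}$ and replace $A$ by $A^{m_1\cdots m_{2r}}$. By
(\ref{eq:gauge}) this preserves the answer, and it makes the whole input
uniform.

We use the parameters
\[
R=n^{2(p+a+1)},\quad D=R(n^r+1),\quad \zeta=n^{-2p}(Dn^{a+1})^{-2},\quad
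m=n/\zeta^2,\quad M=mn^{2p}.
\]
All of them are bounded by fixed powers of $n$.

\medskip\noindent\emph{The table.}
Group the slots into $r$ pairs. For each $i\in[r]$, form a sequence of $M$
pairs. The first is the $i$th input pair, and the others are uniformly
random. Let $x_i(c)$ be the product of the two vectors in the $c$th pair. For
$b\in[M]^r$, put
\[
x(b)=\prod_{i=1}^r x_i(b_i),\qquad F(b)=F_A(x(b)).
\]
We want $F(1,\ldots,1)$. We will estimate the whole table by a procedure
that treats the positions in each sequence symmetrically. Its expected
squared error at $(1,\ldots,1)$ then equals its expected mean squared error
over the table.

\medskip\noindent\emph{A nonlinear formula.}
Draw $R$ independent samples $\omega$. A sample consists of a triple
$(w,A^\circ,x^\circ)$ from Lemma \ref{lem:masks}, the choices
$S,\varsigma,e^*,\tau^*$ of the predictor, and uniform vectors
$z_\alpha\in\X$ conditioned on
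$\sigma_{\tau^*}\prod_{\alpha\in e^*}z_\alpha=x^\circ$. Samples on which the
predictor stops with output $0$ contribute nothing below. Fix a map $\iota$
from $[r]$ onto $e^*$, and define
\[
y_\alpha(b)=z_\alpha\prod_{i:\ \iota(i)=\alpha}x_i(b_i).
\]
For each $b$, these rows are distributed exactly as in step 3 of the
predictor on the input $(AA^\circ,x(b)x^\circ)$. Write its output as
$c_\omega(b)f_\omega(\nu_\omega(b))$, where $c_\omega(b)$ is a sign that we
can compute directly. By Lemmas \ref{lem:predict} and \ref{lem:masks},
\begin{equation}\label{eq:nonlinear}
F(b)\approx\frac1{\gamma R}\sum_\omega w_\omega\,c_\omega(b)\,f_\omega(\nu_\omega(b)),
\end{equation}
with $L^2$ error at most $n^{a+o(1)}R^{-1/2}+n^{-\omega(1)}=o(n^{-p})$.

Consider a coordinate $\nu_{\omega,e}(b)$, where $e<e^*$. By
(\ref{eq:order}), $E=\iota^{-1}(e)$ is a proper subset of $[r]$. By Lemmas
\ref{lem:clique}(3) and \ref{lem:masks}(2), $\nu_{\omega,e}(b)$ is a clipped
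affine combination of at most $n^{K+o(1)}$ values
\begin{equation}\label{eq:calls}
F_A\Big(z\prod_{i\in E}x_i(b_i)\Big).
\end{equation}
The vectors $z$ depend only on $\omega$ and $e$. The coefficients of these
values lie in $[-1,1]$, can be computed directly, and depend on $b$ only
through $(b_i)_{i\in E}$. Each value (\ref{eq:calls}) has at most $2r-1$
slots, so we can estimate it with $\hat F$. Let $\hat\nu_{\omega,e}(b)$ be the
resulting estimate of $\nu_{\omega,e}(b)$. Then
\[
\xi_{\omega,e}(b)=\nu_{\omega,e}(b)-\hat\nu_{\omega,e}(b)
\]
has $L^4$ norm at most $n^{K-p+o(1)}$. Moreover, \emph{it does not depend on
$b_i$ for $i\notin E$}.

\medskip\noindent\emph{Linearization.}
Expand $f_\omega$ around $\hat\nu_\omega(b)$. The second-order remainder is
at most $(\sum_e|\xi_{\omega,e}(b)|)^2$. Its contribution to
(\ref{eq:nonlinear}) has $L^2$ norm at most
\[
n^{a+o(1)}\big(n^{r+K-p+o(1)}\big)^2=n^{3a-2p+o(1)}=o(n^{-p}).
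\]
By sampling, compute estimates $\hat f_\omega(b)$ and $\hat f_{\omega,e}(b)$
in $[-1,1]$ of the value and the partial derivatives of $f_\omega$ at
$\hat\nu_\omega(b)$, each with $L^2$ error at most $n^{-p-a-r-1}$. Use the
same coins for every $b$. We obtain
\begin{equation}\label{eq:linear}
F(b)\approx\sum_\omega c_\omega(b)\hat f_\omega(b)\cdot\frac{w_\omega}{\gamma R}
+\sum_{\omega,e}c_\omega(b)\hat f_{\omega,e}(b)\cdot\frac{w_\omega\,\xi_{\omega,e}(b)}{\gamma R},
\end{equation}
again with $L^2$ error $o(n^{-p})$.

There are at most $D$ products on the right. In each, the first factor is
known and lies in $[-1,1]$. The second is unknown, is at most $n^{a+1}$ in
absolute value, and does not depend on $b_i$ for some known $i$. Group the
products according to this $i$. Scale the first factors by $D^{-1/2}$ and the
second by $D^{1/2}$. In the notation of Section \ref{sec:sampling} with
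$q=r$, the right side of (\ref{eq:linear}) becomes $L\psi^*$. The features
are known, and $|\psi_i^*(b)|\le Dn^{a+1}$. Hence
$\zeta\|\psi^*\|^2=O(n^{-2p})$.

\medskip\noindent\emph{Refitting.}
Now draw $P_1,\ldots,P_r$, independently of the features. For each nonempty
$E\subseteq[r]$, estimate $F$ on the face $E$ by calling $\hat F$ with the
single vector $\prod_{i\in E}x_i(b_i)$ in one slot and the remaining pairs in
the other slots. Call the result $Y_E$. Let $\hat\psi$ be the unique
minimizer of
\[
\mathcal O(\psi)=\sum_{E\ne\emptyset}\|L\psi-Y_E\|_E^2+\zeta\|\psi\|^2 .
\]
Our estimate of the table is $L\hat\psi$, truncated to $[-n^t,n^t]$.

The faces are independent of $F-L\psi^*$, and $\hat F$ is accurate.
Therefore $\E\,\mathcal O(\psi^*)=O(n^{-2p})$. Also,
\[
\cQ(\hat\psi-\psi^*)\le2\mathcal O(\hat\psi)+2\mathcal O(\psi^*)\le4\mathcal O(\psi^*).
\]
Since $m\zeta^2=n$, the event of Lemma \ref{lem:sampling} fails with
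probability $e^{-\Omega(n)}$, and the truncation makes this case negligible.
When the event holds,
\[
\|L\hat\psi-F\|_\emptyset^2\le8\cdot10^r\,\mathcal O(\psi^*)+2\|L\psi^*-F\|_\emptyset^2 .
\]
So the expected mean squared error is $O(n^{-2p})$. By symmetry, the same
bound holds at $(1,\ldots,1)$.

\medskip\noindent\emph{Running time.}
We make one change: if some $P_i$ contains the position $1$, we output $0$.
This event is independent of the input and has probability at most
$rm/M=rn^{-2p}$, so the estimator remains accurate.

Now suppose that the input slots range over lists, with the coins fixed.
Every call to $\hat F$ uses the pairs from a proper subset of $[r]$, and one
more vector. Each vector in those pairs comes from an input list, or is one
of the $M-1$ random vectors drawn for that slot. The additional vector is one
of the vectors $z$ in (\ref{eq:calls}), or one of at most $m^r$ products on a
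face. In both cases it is determined by the coins; this is why we excluded
position $1$. So all calls, for all input tuples, lie in $O(1)$ tables of
$\hat F$, and the number of new vectors in each list is at most a fixed power
of $n$. The remaining work for one tuple consists of computing the features
and solving a least-squares problem. Both take a fixed power of $n$ steps.
Note that the algorithm does not need to know $\gamma$.
\end{proof}

\section{Finding planted cliques}\label{sec:finding}

We now prove Theorems \ref{thm:speedup} and \ref{thm:main}. Given $j\ge1$,
let $t=4Kj$, and let $\cH$ be the set of all shapes on $[t]$. Split a graph
$G$ on $tn$ vertices into $t$ parts. For $H\in\cH$, let $Z_H(G)=F_A(\one)$,
where $A$ is the core read off from $G$. Our statistic is
\[
Z(G)=|\cH|^{-1/2}\sum_{H\in\cH}Z_H(G).
\]
Theorem \ref{thm:eval} evaluates it when there is no clique, but gives no
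guarantee when there is one. Algorithm \ref{alg:main} therefore runs the
estimator on perturbed graphs $G'$, in which the clique is small enough for
(H) to apply.

\begin{algorithm}[t]
\caption{Detecting a Small Clique}\label{alg:main}
Input: an integer $j\ge1$ and a graph $G$ on $tn$ vertices, where $t=4Kj$.
\begin{enumerate}
\item For each $H\in\cH$, repeat the following $n^6$ times.
\begin{enumerate}
\item Thin $G$ at rate $n^{-1/t}$, and then redraw each pair with
probability $1/2$. Call the result $G'$.
\item Estimate $Z_H(G')$ using Theorem \ref{thm:eval}, and truncate the
estimate to $[-n,n]$.
\end{enumerate}
Let $\hat Z_H$ be $n2^{|H|}$ times the average of these estimates, where
$|H|$ is the number of edges of $H$.
\item Accept if $|\cH|^{-1/2}\sum_H\hat Z_H\ge10$.
\end{enumerate}
\end{algorithm}

\begin{lemma}\label{lem:transfer}
Assume (H). Let $G\sim\cP(tn,\rho)$ with $\rho\le n^{-1/2}$, and obtain $G'$
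as in step 1(a). Suppose that a polynomial-time algorithm $\mathcal B$
accepts $G_{tn,1/2}$ with probability at most $n^{-19}$ for large $n\in\cN$.
Then it accepts $G'$ with probability at most $n^{-8}$ for large $n\in\cN$.
\end{lemma}
\begin{proof}
Suppose that the conclusion fails for infinitely many $n$. Let
$\rho_0=n^{-1/2-1/(2t)}$. The planted set that survives in $G'$ has size at
most $\rho_0tn/2$, except with probability $n^{-\omega(1)}$. So there is a
size $s\le\rho_0tn/2$ such that, conditioned on this size, $\mathcal B$
accepts with probability at least $n^{-8}/2$.

We construct an algorithm for $\cP(tn,\rho_0)$. A \emph{trial} redraws each
pair with probability $1/2$, thins the graph at a rate chosen uniformly from
$[0,1]$, permutes the vertices at random, and runs $\mathcal B$. Put
$\beta=n^{-8}/(2(tn+1))$. Run $\lceil200/\beta^2\rceil$ trials, and accept if
any trial accepts. If there is no clique, this happens with probability
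$O(n^{18}\cdot n^{-19})=o(1)$.

Now fix the planted set $S$. With high probability $|S|\ge s$. The number of
its vertices that survive a trial is uniform on $\{0,\ldots,|S|\}$, so a
trial accepts with probability at least $\beta$ on average over the input.
As a function of the pairs not inside $S$, the acceptance probability of a
trial has the form $T_{1/2}f$, where $0\le f\le1$ and $\E f\ge\beta$. By
(\ref{eq:hyper}),
\[
\E\big[1/T_{1/2}f\big]\le(\E\sqrt f)^{-2}\le\beta^{-2}.
\]
Thus $T_{1/2}f\ge\beta^2/20$ with probability at least $0.95$, and in that
case some trial accepts with probability at least $1-e^{-10}$. The advantage
exceeds $4/5$, contrary to (H).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speedup}]
Suppose that (a) is false, so that (H) holds. Algorithm \ref{alg:main} runs
in time $O(n^C)$ for a fixed exponent $C$. We show that it has advantage at
least $4/5$ for $\cP(tn,\rho)$ with $\rho=2^{-j}(tn)^{-1/2}$, for large
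$n\in\cN$. By Section \ref{sec:conv}, this proves (b).

First we show that $Z$ separates the two distributions. If there is no
clique, distinct pairs $(H,h)$ give distinct characters, so $\E Z^2=1$ and
$\Pr[Z\ge9]\le1/81$. If there is a clique, then except with probability
$n^{-\omega(1)}$ every part has $\rho n/2\le|S_i|\le\sqrt n$. Fix such an
$S$. Lemma \ref{lem:clique}(1), with $e=\emptyset$, gives
\[
Z=|\cH|^{1/2}\mu+Z_0+Z_1,\qquad \|Z_1\|_2=o(1),
\]
where $Z_0$ collects the tuples that avoid $S$. These terms are orthogonal,
so $\|Z_0\|_2\le1$. Since $t=4Kj\ge80j$,
\[
|\cH|^{1/2}\mu\ge2^{\frac12\binom{t-K}{2}}\Big(\frac{2^{-j}}{2\sqrt t}\Big)^t
\ge2^{\,t^2/9-t(j+1+\frac12\log_2t)}\ge20 .
\]
Hence $\Pr[Z\le11]\le1/64+o(1)$.

It remains to show that $\E|\hat Z_H-Z_H(G)|=o(1)$ for each $H$, under both
distributions. Each monomial of $Z_H$ has $t$ vertices and $|H|$ edges, so
\[
\E[Z_H(G')\mid G]=n^{-1}2^{-|H|}Z_H(G).
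\]
Let $X$ be the truncated estimate from step 1(b), and call it \emph{bad} if
$|X-Z_H(G')|>n^{-3}$. If there is no clique, all moments of $Z_H$ are $O(1)$,
so $X$ is bad with probability at most
$O(n^{6-2p})+n^{-\omega(1)}\le n^{-19}$. Given $G'$, one can generate $X$ and
check by brute force whether it is bad, all in polynomial time. By Lemma
\ref{lem:transfer}, $X$ is bad with probability at most $n^{-8}$ when there
is a clique.

Every monomial in the expansion of $Z_H^2$ has a nonnegative expectation,
and step 1(a) can only decrease it. So $\E Z_H(G')^2\le\E Z_H(G)^2=O(1)$, by
Lemma \ref{lem:clique}(1). The Cauchy--Schwarz inequality gives
\[
\E|X-Z_H(G')|\le n^{-3}+(n+O(1))\,n^{-4}=O(n^{-3}).
\]
The average of $n^6$ copies of $X$ differs from $\E[X\mid G]$ by at most
$n^{-2}$ in $L^2$. Altogether $\E|\hat Z_H-Z_H(G)|=O(1/n)$.
\end{proof}

The last ingredient uses standard techniques and is proved in the appendix.

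\begin{lemma}\label{lem:gauss}
Let $0\le\lambda(n)\le n^{r/4-\delta}$ be computable in polynomial time,
where $\delta<1$ is a positive rational. If a polynomial-time algorithm has
advantage at least $c>0$ in tensor PCA for infinitely many $n$, then there is
a dense-set test with slack $\delta/(r+2)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Decreasing $\delta$ if necessary, we may take it to be rational and less than
$1$. If the theorem fails, Lemma \ref{lem:gauss} gives a dense-set test, so
Theorem \ref{thm:speedup} applies. Alternative (a) contradicts the
conjecture. If (a) is false, we showed that Algorithm \ref{alg:main} detects
cliques of size $\lceil2^{4-j}\sqrt N\rceil$ in time $O_j(N^C)$, for every $j$
and infinitely many $N$. This is a single program with parameter $j$.

Choose $N_1<N_2<\cdots$ so that the program with parameter $j$ succeeds on
$N_j$ vertices within $N_j^{C+1}$ steps, and $N_j\ge16^j$. Put
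$k(N_j)=\lceil2^{4-j}\sqrt{N_j}\rceil$, and $k(N)=1$ for all other $N$. Then
$k(N)=o(\sqrt N)$. The algorithm that computes $j$ from $k$ and $N$, and runs
the program for at most $N^{C+1}$ steps, contradicts the conjecture.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:norm}]
With high probability $\|W\|_2=O(\sqrt n)$, and hence
$\|Y\|_2\ge\lambda-O(\sqrt n)$. In the first two cases, the vector $x$
satisfies $|Y(x,\ldots,x)|>\sqrt n\log n$, while no unit vector does so for
$W$. In the third, the certificate is found for $W$ with probability bounded
away from zero, but it cannot be found for $Y$. Each case gives a test that
contradicts Theorem \ref{thm:main}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:gauss}}

We convert signs to Gaussians by rejection sampling, as in
\cite{MW15,BBH18}, and then spread out the spike by a rotation, as in
\cite{BB20}. Let $\mathcal A$ be the tensor algorithm, let
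$\eta=\delta/(r+2)$, and let $R_0=\lceil\log^2n\rceil$.

The test tries every guess $(s,\nu')$ in which $s\in[n^{1/2-\eta},n]$ is an
integer and $\nu'\in[n^{-\eta}/2,1]$ is a multiple of $n^{-r-1}$. For each
guess it builds $R_0$ tensors, as follows. Put
\[
\beta=\lambda s^{-r/2}\le n^{-3\eta}.
\]
For $e\in\cE$, let $d\le r^rR_0$ be the number of entries, in all the tensors
together, whose set of indices is exactly $e$. Let $\varphi$ be the standard
Gaussian density on $\R^d$, and define
\[
G(z)=\exp\Big(\beta\sum_iz_i-d\beta^2/2\Big),
\qquad
\chi(z)=\clip\big((G(z)-1)/\nu'\big).
\]
Draw $z$ from $\varphi$, keep it with probability $(1+B_e\chi(z))/2$, and
repeat until a draw is kept, giving up after $n$ attempts. Fill the $d$
entries with the coordinates of $z$.

Since $\beta\sqrt d\le n^{-\eta}\nu'$, Gaussian tail bounds show that $\chi$
and $(G-1)/\nu'$ are at distance $n^{-\omega(1)}$ in $L^1(\varphi)$. The
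latter function has mean zero. So, given $B_e$, the law of $z$ is within
$n^{-\omega(1)}$ of the signed measure with density
\[
\varphi\cdot\big(1+B_e(G-1)/\nu'\big).
\]
If $\E B_e=0$, this averages to $\varphi$. If $\E B_e=\nu'$, it averages to
$\varphi G$, which is the density of $N(\beta\one,I)$.

Rotate each tensor by $O^{\otimes r}$, using an independent Haar-random
orthogonal matrix $O$ for each. Run $\mathcal A$ on these $R_0$ tensors, and
also on $R_0$ fresh tensors of pure noise. The guess \emph{passes} if the
first acceptance rate exceeds the second by $c/2$. The test accepts if some
guess passes.

If the signs are unbiased, the tensors are within $n^{-\omega(1)}$ of
independent pure noise. By Hoeffding's inequality each guess passes with
probability $n^{-\omega(1)}$, and there are only polynomially many guesses.

Suppose instead that $\E B_e=\nu\,\one[e\subseteq S]$. Take $s=|S|$ and
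$|\nu'-\nu|\le n^{-r-1}$. Replacing $\nu$ by $\nu'$ changes the law of the
signs by at most $1/n$ in total variation. Before the rotation, the tensors
are then within $o(1)$ of independent copies of
\[
\beta\,\one_S^{\otimes r}+W=\lambda\,(\one_S/\sqrt s)^{\otimes r}+W .
\]
After the rotation they are within $o(1)$ of independent planted instances of
tensor PCA. This guess passes with probability $1-o(1)$. \qed

\end{document}
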